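\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\bs}{\mathbf{\Sigma}}
\newcommand{\slower}{\underline{s}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\mb}{\overline{m}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\IZ}{\mathbb Z}

\title{Sofic dimension one and large cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

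\begin{document}

\begin{abstract}
We construct finitely generated sofic groups whose Bernoulli actions have sofic dimension one and arbitrarily large cost. We deduce that every pair $1\leq a\leq c<\infty$ occurs as the sofic dimension and the cost of an ergodic equivalence relation. The proof combines an entropy inequality for sofic dimension with a measurable folding argument that bounds cost from below. The same argument shows that the Bernoulli actions of a random group with $n$ generators and a fixed number of long relators have cost $n-o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we compare two ways of counting the generators of a probability measure preserving (pmp) equivalence relation $R$. The \emph{cost} \cite{Ga} is the infimum of the measures of the families of partial isomorphisms that generate $R$. The \emph{sofic dimension} $s(R)$ of Dykema, Kerr and Pichot \cite{DKP} is the exponent for which $R$ has about $d^{s(R)d}$ approximate models on $d$ points. Its lower version is denoted by $\slower(R)$.

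It was proved in \cite{DKP} that $s(R)\leq\cost(R)$, with equality for treeable relations. The authors doubted that equality always holds, and left open how the two invariants are related. One could still hope that a sofic relation with the growth exponent of the hyperfinite relation must be cheap to generate. Our main result is that this fails.

\begin{theorem}\label{th1}
For every $M$ there is a finitely generated sofic group such that the orbit relation $R$ of each of its nontrivial Bernoulli actions satisfies
\[
\slower(R)=s(R)=1\qquad\text{and}\qquad \cost(R)\geq M.
\]
\end{theorem}

An ergodic, finitely generated, sofic relation on a nonatomic space satisfies $1\leq s(R)\leq\cost(R)<\infty$. It follows from our construction that there is no other constraint.

\begin{theorem}\label{th2}
For all real numbers $1\leq a\leq c$ there is an ergodic finitely generated pmp equivalence relation $R$ with $\slower(R)=s(R)=a$ and $\cost(R)=c$.
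\end{theorem}

The proofs have two independent parts. The first strengthens the inequality $s\leq\cost$ by allowing $R$ to be generated fractionally.

\begin{theorem}\label{th3}
Let $R$ be an ergodic finitely generated pmp equivalence relation, and let $R_1,\dots,R_N$ be subrelations whose full groups contain a common aperiodic element. Suppose that $R$ is generated by finitely many subrelations, each of which is contained in at least $k$ of the $R_i$. Then
\[
s(R)-1\leq\frac1k\sum_{i=1}^N(\cost(R_i)-1).
\]
\end{theorem}

The second is a lower bound for cost (Theorem \ref{T-fold}). In its simplest application it determines the cost of the Bernoulli actions of generic groups up to an error that tends to zero.

\begin{theorem}\label{th4}
Fix $n\geq2$, $k\geq1$ and $\e>0$. Let $\Gamma=\langle t_1,\dots,t_n\mid r_1,\dots,r_k\rangle$, where the $r_i$ are independent uniform cyclically reduced words of length $\ell$. With probability tending to one as $\ell\to\infty$, every nontrivial Bernoulli action of $\Gamma$ has cost at least $n-\e$.
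\end{theorem}

To see how the two parts fit together, consider subrelations $R_1,\dots,R_{2k}$ of cost $1+w$, and generators $z_I$ of $R$ indexed by the $k$-element subsets of $\{1,\dots,2k\}$, with $z_I\in[R_i]$ for $i\in I$. Theorem \ref{th3} gives $s(R)\leq1+2w$. On the other hand, it takes $k+1$ of the $R_i$ to contain all the $z_I$. We impose the inclusions by long random relators and show that a graphing has no essentially cheaper option. Doing this infinitely often in one group, with $w\to0$ and $kw$ bounded below, proves Theorem \ref{th1}.

We now describe the earlier work. Sofic dimension was extended to groupoids in \cite{DKP2} and studied further in \cite{GP}, where the emphasis is on free product formulas that agree with those for cost. The classical lower bound for cost is Gaboriau's inequality $\cost\geq1+\beta_1^{(2)}$ \cite{Ga2}. A recent preprint of OpenAI \cite{OAI} goes beyond it, giving a group whose Bernoulli action has cost greater than one while other free actions have cost tending to one. This is the closest predecessor of our cost estimates. We borrow from it the general strategy of playing expansion against a minimal generating graph, but we use none of its statements.

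For the groups in Theorem \ref{th4}, the infimum of the costs of all free actions is $\max(n-k,1)$. This is due to Poulin and Wr\'obel \cite{PW} for $k=1$ and to Donoso-Echenique and Silva \cite{DS} in general, and both papers leave the Bernoulli action open. By \cite{AW} that action has the largest cost among free actions. Theorem \ref{th4} says that this cost is asymptotically the trivial upper bound $n$, so that the relators save almost nothing.

Foldings go back to Stallings \cite{St} and were used in the measurable setting by Gaboriau \cite{Ga}. Shortening a minimal graph along a generic relator is the method of Arzhantseva and Ol'shanskii \cite{AO}, and our potential function is in the spirit of the perimeter of McCammond and Wise \cite{MW}. Theorem \ref{th3} rests on Shearer's inequality \cite{CGFS}. Entropy is used in a similar way to count solutions of functional dependencies in database theory \cite{GLVV}, and the sets $I$ above are a standard example of the gap between fractional and integral covers.

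The groups in Theorem \ref{th1} are given by infinite presentations, and we do not obtain a finitely presented example. We also do not decide whether $s(R)\leq1+\beta_1^{(2)}(R)$ always holds.

\section{Definition of $s(R)$, readings, and complexes}\label{S-def}

Throughout, $(X,\mu)$ is a standard nonatomic probability space, sets and maps are Borel, and null sets are ignored. Groups act on the right.

We follow the notation of \cite{DKP}. Thus $[R]$ is the full group of $R$ and $\bb R$ is its semigroup of partial isomorphisms, with the uniform distance. For a finite set $F\subset\bb R$, the set $\bs F_\pm^n$ consists of the orthogonal sums of products of $n$ elements of $F\cup F^{-1}\cup\{1\}$. An \emph{$(F,n,\delta,d)$-microstate} is a unital map from $\bb R$ to the partial permutations of $d$ points that is multiplicative and trace preserving to within $\delta$ on $\bs F_\pm^n$. If $\mathrm{NSA}(F,n,\delta,d)$ is the number of restrictions of microstates to $F$, then
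\[
s(F)=\inf_{n}\,\inf_{\delta>0}\,\limsup_{d\to\infty}\frac{\log\mathrm{NSA}(F,n,\delta,d)}{d\log d},
\]
and $\slower(F)$ is defined with a lower limit. The set $F$ is \emph{dynamically generating} if $\bigcup_n\bs F_\pm^n$ is dense in $\bb R$. An ergodic finitely generated relation has such a set, and the values $s(R)=s(F)$ and $\slower(R)=\slower(F)$ do not depend on its choice \cite[Proposition 2.6, Theorem 4.1]{DKP}.

We use the following facts about cost \cite{Ga,KM}. An aperiodic amenable relation has cost one, and an ergodic relation of finite cost is finitely generated. If $Z$ meets every class and carries the normalized measure, then
\begin{equation}\label{E-ind}
\cost(R|_Z)-1=(\cost(R)-1)/\mu(Z).
\end{equation}
If $R_1$ and $R_2$ have finite cost and $R_0$ is aperiodic and amenable, then
\begin{equation}\label{E-amalg}
\cost(R_1*_{R_0}R_2)=\cost(R_1)+\cost(R_2)-1.
\end{equation}

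\begin{lemma}\label{L-rel}
If $R_0\subset R$ is aperiodic and $\cost(R)<1+c$, then $R$ is generated by $R_0$ and a countable family $\Phi\subset\bb R$ with $\sum_{\phi\in\Phi}\mu(\dom\phi)<c$.
\end{lemma}

\begin{proof}
Choose a set $Z$ of small measure meeting every $R_0$-class, and apply \eqref{E-ind} to a nearly optimal graphing of $R|_Z$.
\end{proof}

We next fix the presentations with which we work.

\begin{definition}\label{D-pres}
A \emph{symmetric presentation} consists of a group $Q$ acting on an alphabet $S$ by $t\mapsto t^q$, and a set $\cR$ of cyclically reduced words, called \emph{types}. Each type $r$ comes with an integer $p_r\geq1$ and five disjoint subwords of length at least $3p_r$, called its \emph{blocks}. The \emph{relators} are the words $r^q$, and $\Lambda$ is the group they define. We require that every subword of the cyclic word $r$ of length greater than $p_r$ occur at only one position in only one of the cyclic words $(r'^{\,q})^{\pm1}$, $(r',q)\in\cR\times Q$.

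A \emph{reading} of $r^q$ is a subword of length $|r|-3p_r$ of the cyclic word $r^q$.
\end{definition}

Such a presentation satisfies $C'(1/6)$, and $Q$ acts on $\Lambda$. A reading contains at least three of the five blocks, so two readings of a relator have a block in common.

\begin{lemma}\label{L-Green}
Consider a symmetric presentation.
\begin{enumerate}
\item Let $u$ be a letter or the empty word. If a reduced word $w\neq u$ equals $u$ in $\Lambda$, then $w$ or $w^{-1}$ contains a reading.
\item If every block contains three consecutive letters with positive exponent, then for distinct $t,u\in S$ the elements $tu^{-1}$ and $t^{-1}u$ freely generate a subgroup of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cyclic reduction of $wu^{-1}$ is a subword of $w$, possibly followed by $u^{-1}$. By Greendlinger's lemma \cite[Section V.4]{LS}, this cyclic word is either a relator or its inverse, or it has two disjoint subwords, each of which is a relator or its inverse with at most three pieces removed. In the second case one of these subwords lies in $w$. In both cases (1) follows.

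(2) A nontrivial reduced word in $tu^{-1}$ and $t^{-1}u$ is reduced as a word in $t,u$, and has no three consecutive exponents of the same sign. Now apply (1).
\end{proof}

From here to the end of Section \ref{S-prelim}, and in Section \ref{S-fold}, we fix a symmetric presentation with $Q$, $S$ and $\cR$ finite, and a pmp action of $\Lambda\rtimes Q$ on $X$ in which $Q$ acts freely. We also fix a $Q$-invariant set $T\subset S$ of \emph{target letters}.

A \emph{space over $X$} is a standard Borel space $Z$ with a map $\pi:Z\to X$ such that the \emph{mass}
\[
m(Z)=\int_X\#\pi^{-1}(x)\,d\mu(x)
\]
is finite. For spaces on which $Q$ acts compatibly with $\pi$ we write $\mb(Z)=m(Z)/|Q|$. Sets of edges, paths and faces are measured through their initial vertices. As the action is pmp, any other distinguished vertex gives the same mass.

\begin{definition}
Let $C\subset S$ be $Q$-invariant. The \emph{core} associated with $C$ is the graph with vertex set $X$ and an edge labelled $t$ from $x$ to $xt$ for all $x\in X$ and $t\in C$. A \emph{complex} $Y$ with core $C$ is a directed $S$-labelled graph containing this core, together with a family of \emph{faces} attached along closed paths labelled by relators, such that:
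\begin{enumerate}
\item the vertices, edges and faces are spaces over $X$ with a compatible $Q$-action, and an edge labelled $t$ from $v$ to $v'$ has $\pi(v')=\pi(v)t$;
\item every vertex is joined to the core by a path;
\item outside the core, the vertex degrees and the numbers of faces through an edge are bounded.
\end{enumerate}
We write $\cV$ and $\cE$ for the vertices and edges outside the core, $\cF$ for the faces, and $\cF_r$ for the faces of type $r$.

The complex is \emph{folded} if distinct edges with the same label have distinct origins and distinct termini, distinct faces have distinct boundary paths, and no face lies in the core. It is \emph{spanning} if for all $t\in T$ and $x\in X$ there is a path from $x$ to $xt$ whose label equals $t$ in $\Lambda$.
\end{definition}

In a folded complex a path is determined by its label and any one of its vertices, taken at a given position. We write $vt$ for the end of the edge labelled $t$ at $v$. The maps $v\mapsto vt$ are partial injections that preserve mass. The condition $vt\notin U$ is understood to hold when $vt$ is undefined.

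Let $R$ be the orbit relation of the action. A space $Z$ over $X$ gives a Hilbert module $\cH(Z)=\int_X^\oplus\ell^2(\pi^{-1}[x]_R)\,d\mu(x)$ of dimension $m(Z)$ over the von Neumann algebra of $R$; see \cite{Ga2}. The cellular coboundary maps, on cochains vanishing on the core, are bounded module maps
\[
\cH(\cV)\xrightarrow{\ \delta_0\ }\cH(\cE)\xrightarrow{\ \delta_1\ }\cH(\cF).
\]
We put
\[
\beta(Y)=\frac{\dim\ker\delta_1-m(\cV)}{|Q|}=\mb(\cE)-\mb(\cV)-\frac{\rk\delta_1}{|Q|}.
\]
Condition (2) makes $\delta_0$ injective. Therefore
\begin{equation}\label{E-beta}
\beta(Y)\geq0\qquad\text{and}\qquad \mb(\cE)-\mb(\cV)\leq\beta(Y)+\mb(\cF).
\end{equation}

\section{Preliminary technical lemmas}\label{S-prelim}

We use four operations on complexes, always performed $Q$-equivariantly.

To \emph{attach} faces along a family of paths labelled by proper subwords of cyclic relators, with bounded overlap, we complete each path by a new arc and fill the resulting loop. \emph{Collapsing} is the inverse operation. To \emph{fold}, we identify vertices joined by a path with freely trivial label, and then edges with the same label and origin. We keep one face from each set of faces with the same image, and discard the faces that land in the core. To \emph{prune} a folded complex, we repeatedly delete the vertices of degree one outside the core, together with their edges, and pass to the limit.

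\begin{lemma}\label{L-moves}
These operations take spanning complexes to spanning complexes. Folding does not increase $\beta$, and the other operations preserve it.
\end{lemma}

\begin{proof}
Paths are carried along by attaching and folding. Under collapsing they can be rerouted around the deleted faces. Reduced paths between core vertices, boundaries of faces, and shortest paths from the remaining vertices to the core all survive pruning. This proves the first assertion.

Choose one edge in each attached arc. A cocycle on the new complex is the same thing as a cocycle on the old one together with arbitrary values on the other new edges. Those edges have the same mass as the new vertices, so $\beta$ is unchanged. In pruning, the deleted edges lie on no face and have the same mass as the deleted vertices.

Let $f:Y\to Y'$ be the folding map. It has finite fibres, as it commutes with $\pi$. Choose a transversal for its fibres on vertices that contains $X$, and let $\cV_1$ be the complement, so that $m(\cV_1)=m(\cV)-m(\cV')$. Let $\cH_j\subset\ker\delta_1'$ consist of the cocycles on $Y'$ that vanish on all edges with more than $j$ preimages. Then $\dim\cH_j\to\dim\ker\delta_1'$, and
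\[
\cH_j\oplus\cH(\cV_1)\to\ker\delta_1,\qquad(\xi,g)\mapsto f^*\xi+\delta_0g
\]
is a bounded module map. Suppose that it kills $(\xi,g)$. Two vertices in one fibre of $f$ are joined by a path whose image backtracks completely, and $f^*\xi$ sums to zero along this path. So $g$ is constant on fibres. Hence $g=0$, and then $\xi=0$. Comparing dimensions and letting $j\to\infty$ gives $\beta(Y')\leq\beta(Y)$.
\end{proof}

The next lemma absorbs a subgraph into the core.

\begin{lemma}\label{L-absorb}
Let $Y$ be a spanning complex with core $C$. Let $U$ be an invariant set of vertices, and let $\Upsilon\subset\cE$ be an invariant set of edges with both ends in $U$. Let $C'\supset C$ be invariant and contain the labels of $\Upsilon$. Then there is a folded spanning complex $Y'$ with core $C'$ such that $\mb(\cF_r')\leq\mb(\cF_r)$ for all $r$ and
\[
\beta(Y')\leq\beta(Y)-\mb(\Upsilon)+\mb(U\setminus X)+\mb(\cF_\Upsilon),
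\]
where $\cF_\Upsilon$ is the set of faces that use an edge of $\Upsilon$. In particular,
\begin{equation}\label{E-sub}
\beta(Y)\geq\mb(\Upsilon)-\mb(U\setminus X)-\mb(\cF).
\end{equation}
\end{lemma}

\begin{proof}
Enlarge the core to that of $C'$, and identify $U$ and $\Upsilon$ with their images in it under $\pi$. This removes $U\setminus X$ from $\cV$ and $\Upsilon$ from $\cE$. The components of $\delta_1$ indexed by $\cF\setminus\cF_\Upsilon$ do not involve $\Upsilon$, so the rank of $\delta_1$ falls by at most $m(\cF_\Upsilon)$. Now fold. For \eqref{E-sub}, take $C'=S$ and use $\beta(Y')\geq0$.
\end{proof}

We now show that paths labelled by a long random word can overlap heavily only in the presence of an almost invariant set. Call a stationary Markov chain on a finite set $A$ of letters and inverse letters \emph{admissible} if it is irreducible and aperiodic and its possible transitions form a connected bipartite graph on $A\sqcup A$.

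\begin{lemma}\label{L-word}
Fix an admissible chain and $\eta>0$. With probability tending to one as $\ell\to\infty$, a sample $B$ of length $\ell$ contains every word of length three that the chain can produce, and has the following property, for every presentation and action.

Let $Z$ be a set of positive mass of initial vertices of paths labelled $B$ in a folded complex, and let $Z^*$ be the set of vertices on these paths. If $m(Z^*)\leq(\log\ell)^2m(Z)$, then there is a set $U\subset Z^*$ of positive mass with
\begin{equation}\label{E-inv}
m\{v\in U:vt\notin U\}\leq\eta\,m(U)\qquad(t\in A).
\end{equation}
\end{lemma}

\begin{proof}
Put $h=\lfloor\sqrt{\log\ell}\rfloor$. The chain can produce $\ell^{o(1)}$ words of length at most $h+2$, and each has probability at least $\ell^{-o(1)}$. By exponential mixing, the number of occurrences of such a word in $B$ has variance $O(h\ell)$. By Chebyshev's inequality we may therefore assume that each of these words occurs with frequency $1+o(1)$ times its probability, uniformly. The errors $o(1)$ below depend only on this estimate.

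Write $B=t_1\cdots t_\ell$. Choose $v_0\in Z$ according to the normalized mass and, independently, a uniform integer $j\in[2h,\ell-2h]$. Put $v_i=v_0t_1\cdots t_i$. Given $j$, the vertex $v_j$ is uniform on a subset of $Z^*$ of mass $m(Z)$. So the mutual information $I(v_j;j)$ is at most $2\log\log\ell$. The letters $t_{j+i}$ are functions of $j$, and the chain rule gives
\[
\sum_{i=0}^{h-1}I(v_j;t_{j+i+1}\mid t_j,\dots,t_{j+i})\leq2\log\log\ell .
\]
Fix an $i$ whose term is $o(1)$. Since $v_{j+i}$ is a function of $v_j,t_{j+1},\dots,t_{j+i}$, we have
\begin{align*}
I(v_{j+i};t_{j+i+1}\mid t_{j+i})\leq{}&I(v_j;t_{j+i+1}\mid t_j,\dots,t_{j+i})\\
&+I(t_j,\dots,t_{j+i-1};t_{j+i+1}\mid t_{j+i}).
\end{align*}
The last term is also $o(1)$, by the frequency estimate and the Markov property.

Let $\nu$ be the law of $v_j$. Let $\nu_{tu}$, $\nu_{t\bullet}$ and $\nu_{\bullet u}$ be its laws conditional on $(t_j,t_{j+1})=(t,u)$, on $t_j=t$ and on $t_{j+1}=u$. Shifting $j$ by at most $h$ changes these by $o(1)$ in total variation. Pinsker's inequality thus gives $\|\nu_{tu}-\nu_{t\bullet}\|=o(1)$ for every possible transition $tu$. Reading $B$ backwards gives $\|\nu_{tu}-\nu_{\bullet u}\|=o(1)$. By admissibility, all these measures are within $o(1)$ of $\nu$.

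The map $v\mapsto vt$ carries $\nu_{\bullet t}$ to within $o(1)$ of $\nu_{t\bullet}$. So the density $f$ of $\nu$ satisfies
\[
\sum_{t\in A}\int(f(v)-f(vt))_+\,dm(v)=o(1),
\]
where $f(vt)=0$ if $vt$ is undefined. With $U_\lambda=\{f>\lambda\}$, the left side equals $\int_0^\infty\sum_tm\{v\in U_\lambda:vt\notin U_\lambda\}\,d\lambda$, while $\int_0^\infty m(U_\lambda)\,d\lambda=1$. For large $\ell$, some $U_\lambda$ has the required property.
\end{proof}

The following lemma is the only place where the lower bound for cost uses that the action is Bernoulli.

\begin{lemma}\label{L-gap}
Suppose that $g=tu^{-1}$ and $g'=t^{-1}u$ freely generate a group that acts on $X$ as a Bernoulli shift. If a set $U$ of positive mass satisfies \eqref{E-inv} for the letters $t$ and $u$, then $m(U)\geq1-16\eta$.
\end{lemma}

\begin{proof}
The function $x\mapsto\#(U\cap\pi^{-1}(x))$ is moved by at most $2\eta\,m(U)$ in $L^1(X)$ by each of $t$ and $u$. Let $X_j$ be the set on which it is at least $j$. Then $\sum_{j\geq1}\mu(X_j)=m(U)$ and
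\[
\sum_{j\geq1}\big(\mu(X_jg\,\triangle\,X_j)+\mu(X_jg'\,\triangle\,X_j)\big)\leq8\eta\,m(U).
\]
The representation of $\langle g,g'\rangle$ on $L^2_0(X)$ is a multiple of the regular one. By Kesten's theorem \cite{Ke}, the $j$th term is at least
\[
(4-2\sqrt3)\,\mu(X_j)(1-\mu(X_j))\geq\tfrac12\mu(X_j)(1-\mu(X_1)).
\]
Summing gives $1-\mu(X_1)\leq16\eta$, and $m(U)\geq\mu(X_1)$.
\end{proof}

\section{Microstates and Shearer's inequality}

Let $F\subset\bb R$ be finite. Whenever $(F,n,\delta,d)$-microstates exist, let $\p$ be uniformly distributed on the set of their restrictions to $F$. For $E\subset F$, let $h(E)$ be the Shannon entropy of $\p|_E$ divided by $d\log d$. Thus
\[
h(F)=\frac{\log\mathrm{NSA}(F,n,\delta,d)}{d\log d}.
\]
In this section $o(1)$ denotes an error that can be made as small as we wish by taking $n$ large, then $\delta$ small, and then $d$ large.

\begin{lemma}\label{L-ent}
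Let $t\in F$ and $E\subset F$.
\begin{enumerate}
\item If $t$ is within $\eta$ of $\bs E_\pm^l$ for some $l$, then $h(E\cup\{t\})\leq h(E)+\eta+o(1)$.
\item We have $h(\{t\})\leq\mu(\dom t)+o(1)$. If $t$ is a projection, then $h(\{t\})=o(1)$.
\item If $t\in[R]$ is aperiodic, then $h(\{t\})=1+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A ball of radius $\eta$ in the partial permutations of $d$ points has at most $2^d(d+1)^{\eta d}$ elements.

(1) Microstates approximately preserve products, inverses, orthogonal sums and distances \cite[Lemmas 3.2 and 3.5]{DKP}. So $\p(t)$ is within $\eta+o(1)$ of a partial permutation determined by $\p|_E$.

(2) The partial permutation $\p(t)$ is within $\mu(\dom t)+o(1)$ of the empty one. If $t$ is a projection, it is within $o(1)$ of one of the $2^d$ projections.

(3) The domain of $\p(t)$ has density $1-o(1)$, and each fixed power of $\p(t)$ fixes a proportion $o(1)$ of the points. Hence its graph has $o(1)d$ components. A permutation commuting with $\p(t)$ is determined by the image of one point in each component, so $\p(t)$ has at least $d!/d^{\,o(1)d}$ conjugates. The law of $\p$ is invariant under conjugation, which gives the lower bound. The upper bound is (2).
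\end{proof}

If $R$ is sofic, then microstates exist for all large $d$: take disjoint copies of a better one and add a bounded number of points. So (3) shows that
\begin{equation}\label{E-one}
\slower(R)\geq1
\end{equation}
for ergodic finitely generated sofic $R$, as was observed in \cite{DKP2}.

\begin{proof}[Proof of Theorem \ref{th3}]
We may assume that $R$ is sofic and that the $R_i$ have finite cost. Let $g$ be the common aperiodic element, let $S_j$ be the generating subrelations, and let $F_0$ be a finite dynamical generating set. Fix $\eta>0$.

Choose finite sets $E_j\subset\bb{S_j}$, with union $E$, such that each element of $F_0$ is within $\eta/|F_0|$ of some $\bs E_\pm^l$. Let $D_i$ consist of $g$ and the sets $E_j$ with $S_j\subset R_i$. Take a graphing of $R_i$ of cost at most $\cost(R_i)+\eta$. There is a finite set $\Phi_i$, made of elements of this graphing and of projections, such that each element of $D_i$ is within $\eta/|D_i|$ of some $\bs(\Phi_i)_\pm^l$.

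Let $F$ be the union of all these finite sets. It is dynamically generating, so $s(F)=s(R)$. By Lemma \ref{L-ent},
\begin{gather*}
h(D_i)\leq\cost(R_i)+2\eta+o(1),\\
h(F)\leq h(F_0)+o(1)\leq h(E\cup\{g\})+\eta+o(1).
\end{gather*}
Each $E_j$ lies in at least $k$ of the $D_i$. Shearer's inequality \cite{CGFS}, applied conditionally on $\p(g)$, gives
\[
k\big(h(E\cup\{g\})-h(\{g\})\big)\leq\sum_{i=1}^N\big(h(D_i)-h(\{g\})\big).
\]
As $h(\{g\})=1+o(1)$, we obtain
\[
s(R)-1\leq\eta+\frac1k\sum_{i=1}^N(\cost(R_i)-1+2\eta).
\]
Let $\eta\to0$.
\end{proof}

\section{The folding theorem}\label{S-fold}

We return to the setting of Section \ref{S-def}. For each type $r$ fix constants $\e_r>0$ and $H_r>0$, and let $\omega_r|Q|$ be the number of letters that occur in the relators $r^q$.

\begin{definition}
An invariant set $C\subset S$ is \emph{closed} if it contains all the letters of a type whenever it contains all the letters of one of its blocks.

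A folded complex is \emph{sparse} if the following holds for every type $r$ and every block $B$ of $r$. Let $Z$ be a set of initial vertices of paths labelled $B$, none of them contained in the core, and let $D$ be the $Q$-saturation of the set of edges on these paths. Then $\mb(D)\geq H_r\,m(Z)$.

We write $\cY(C,c)$ for the class of folded spanning complexes with core $C$ such that $\beta(Y)\leq c$ and $\mb(\cF_r)\leq\e_r$ for all $r$.
\end{definition}

Note that $\mb(\cF_r)$ is the mass of the faces labelled by $r$ itself. The same holds for any invariant family of faces of type $r$.

\begin{theorem}\label{T-fold}
Let $C$ be closed and $c\geq0$. Assume that $\sum_r\e_r\leq1$ and that
\begin{equation}\label{E-H}
H_r\e_r\geq4\omega_r+200(c+1)p_r\qquad(r\in\cR).
\end{equation}
If $\cY(C,c)$ is nonempty and all its members are sparse, then
\[
c\geq\frac{|T\setminus C|}{|Q|}-\sum_r\e_r .
\]
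\end{theorem}

\begin{proof}
The potential
\[
\Psi(Y)=\mb(\cE)-\sum_r4p_r\,\mb(\cF_r)
\]
is bounded below on $\cY=\cY(C,c)$. Fix $0<\gamma<\min_r\e_r/4$ and choose $Y_0\in\cY$ with $\Psi(Y_0)<\inf_\cY\Psi+\gamma$. By pruning, we may assume that every vertex of $Y_0$ outside the core has degree at least two.

We shall use the following consequence of closedness. If a path labelled by a block of a relator lies in the core of a folded complex, then it extends to a closed path in the core labelled by that relator. In particular, no block of a face lies in the core.

\begin{claim}
In $Y_0$ we have $\mb(\cF_r)\leq\e_r/2$ for every $r$.
\end{claim}

\begin{proof}[Proof of Claim 1]
Call a vertex \emph{ordinary} if it lies outside the core and has degree two. Call a face of type $r$ \emph{thin} if its boundary has a subpath of length $8p_r$ whose interior vertices are ordinary, and \emph{thick} otherwise.

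Such a subpath is an arc, since every vertex is joined to the core. A face that uses one of its edges runs through all of it. As the label of the arc is longer than $p_r$ and $Y_0$ is folded, only one face does so, and only once. We can therefore collapse all thin faces of type $r$ simultaneously, along one arc each. The result is in $\cY$, and $\Psi$ falls by $4p_r$ times the normalized mass of these faces. So that mass is less than $\gamma$.

To bound the thick faces, count the half-edges of $\cE$. Their normalized mass at core vertices, plus the normalized integral of $\deg v-2$ over $\cV$, equals $2(\mb(\cE)-\mb(\cV))$. By \eqref{E-beta} this is at most $2(c+1)$. Since $\deg v\leq3(\deg v-2)$ when $\deg v\geq3$, the half-edges of $\cE$ at vertices that are not ordinary have normalized mass at most $6(c+1)$.

An edge of $\cE$ on a thick face of type $r$ lies on a path of length less than $8p_r$ that starts with one of these half-edges and continues through ordinary vertices. Adding the core edges, we see that the thick faces of type $r$ cover a set of edges of normalized mass at most $\omega_r+48(c+1)p_r$. Apply sparseness to their first blocks. By \eqref{E-H}, these faces have normalized mass at most $\e_r/4$.
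\end{proof}

A path labelled by a reading of a relator is \emph{open} if it does not extend to a closed path labelled by that cyclic relator. Two open paths \emph{conflict} if they belong to the same relator and contain the same subpath labelled by one of its blocks.

\begin{claim}
Let $Y\in\cY$, and let $\cB$ be an invariant family of open paths, no two of which conflict. Let $Y'$ be obtained by attaching faces along $\cB$ and folding. Then $\Psi(Y')\leq\Psi(Y)-\mb(\cB)$.
\end{claim}

\begin{proof}[Proof of Claim 2]
Write $\cB_r$ for the paths of type $r$, and $m_r$ for the normalized mass of the faces of type $r$, old or new, that are discarded in folding. Let $D$ be the set of edges of $Y$, core edges included, that become identified with another edge of $Y$. Then
\[
\mb(\cE')\leq\mb(\cE)+\sum_r3p_r\,\mb(\cB_r)-\tfrac12\mb(D)
\]
and $\mb(\cF_r')=\mb(\cF_r)+\mb(\cB_r)-m_r$.

Each face, old or new, has at least three of its blocks in $Y$, and none of these lies in the core. Two distinct faces with the same label never have the same path in $Y$ as a given block. For two old faces this holds because $Y$ is folded. For an old and a new face it follows from openness, and for two new faces from the absence of conflicts.

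We show that each discarded face has a block in $Y$ all of whose edges are in $D$. If the face lands in the core, then its letters are in $C$. Its blocks in $Y$ then avoid the core, and each of their edges becomes identified with a core edge. Otherwise the face has the same image as a face that is kept. The two have a common block index for which both block paths are in $Y$. These paths are distinct, so they differ at every position, and they become identified.

For some block of $r$, the discarded faces accounted for by that block have normalized mass at least $m_r/5$. Sparseness of $Y$ gives $\mb(D)\geq H_rm_r/5$. By \eqref{E-H} we have $\sum_rp_r/H_r\leq1/200$, and so
\[
\sum_r4p_rm_r\leq20\,\mb(D)\sum_r\frac{p_r}{H_r}\leq\tfrac12\mb(D).
\]
Hence $\Psi(Y')-\Psi(Y)\leq-\sum_rp_r\,\mb(\cB_r)\leq-\mb(\cB)$.
\end{proof}

We now construct complexes $Y_j\in\cY$ and numbers $\tau_j\geq0$, with $\tau_0=0$, such that
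\[
\Psi(Y_j)\leq\Psi(Y_0)-\tau_j\qquad\text{and}\qquad\mb(\cF_r(Y_j))\leq\e_r/2+\tau_j .
\]
The first inequality forces $\tau_j<\gamma$.

Given $Y_j$, each open path conflicts with boundedly many others. Choose a maximal Borel family without conflicts \cite{KST} among the open paths of the relators $r\in\cR$, and let $\cB$ be its $Q$-saturation. Attaching faces along an invariant subfamily of normalized mass at most $\gamma$ and folding gives a member of $\cY$, by Lemma \ref{L-moves} and because $\e_r/2+2\gamma\leq\e_r$. By Claim 2, a subfamily of normalized mass exactly $\gamma$ would bring $\Psi$ below its infimum. As $\mu$ is nonatomic, it follows that $\mb(\cB)<\gamma$. So we may use all of $\cB$ to define $Y_{j+1}$, and put $\tau_{j+1}=\tau_j+\mb(\cB)$.

Every open path of $Y_j$ shares a block with a member of $\cB$. Since $Y_{j+1}$ is folded, its image lies on the corresponding closed path. Thus every path of $Y_j$ labelled by a reading can be replaced in $Y_{j+1}$ by the complementary path, which is shorter and has the same label in $\Lambda$.

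Let $t\in T$, and let a path of length at most $j$ in $Y_0$ join $x$ to $xt$, with label equal to $t$ in $\Lambda$. By Lemma \ref{L-Green}(1) and induction, $Y_j$ has an edge labelled $t$ from $x$ to $xt$. Since $Y_0$ is spanning, the set $\Upsilon_j$ of edges of $Y_j$ that join core vertices and have labels in $T\setminus C$ satisfies $\mb(\Upsilon_j)\to|T\setminus C|/|Q|$. The theorem follows from \eqref{E-sub} with $U=X$.
\end{proof}

\section{Bernoulli actions of random groups}

\begin{proof}[Proof of Theorem \ref{th4}]
Take $Q=1$, $S=T=\{t_1,\dots,t_n\}$ and $C=\{t_1\}$. Fix a small $\eta>0$. Choose five disjoint blocks of length $\lfloor\ell/5\rfloor$ in each relator, and put
\[
p_r=\lceil K\log\ell\rceil,\qquad H_r=(\log\ell)^{3/2},\qquad\e_r=\eta/k .
\]
For $K$ large, the condition on subwords in Definition \ref{D-pres} holds with probability tending to one; this is the usual logarithmic bound on pieces (see \cite{DS}). The relators are samples of the non-backtracking chain, which is admissible, conditioned on an event of probability bounded below. So we may assume that all blocks satisfy Lemma \ref{L-word}. In particular each block contains $t_1^3$ and $t_2$, so $C$ is closed and Lemma \ref{L-Green}(2) applies. For large $\ell$, \eqref{E-H} holds for all $c\leq n$.

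Suppose that a Bernoulli action has cost less than $n-\e$, and put $c=n-1-\e$. Apply Lemma \ref{L-rel} to the orbit relation of $t_1$, which is aperiodic because $\Gamma$ is torsion-free. We may assume that each $\phi\in\Phi$ is a restriction of a group element. Finitely many of them, together with $t_1$, connect $x$ to all the $xt_i$, except for $x$ in a set of arbitrarily small measure.

For each of these $\phi$ and each $x\in\dom\phi$, attach to the core an arc from $x$ to $\phi(x)$, labelled by a word for the group element. Add the edges from $x$ to $xt_i$ on the exceptional set. The resulting complex is spanning, because the action is free. It has no faces, and $\beta$ is the mass of the added arcs and edges, which is less than $c$. After folding, we see that $\cY(C,c)$ is nonempty.

If all its members are sparse, Theorem \ref{T-fold} gives $c\geq n-1-\eta$. Otherwise some member $Y$ has a block and a set $Z$ with $m(Z^*)<2H_rm(Z)$. For large $\ell$, Lemmas \ref{L-word} and \ref{L-gap} give a set $U$ that satisfies \eqref{E-inv} for all letters and has $m(U)\geq1-16\eta$. The set $\Upsilon$ of edges of $\cE$ with both ends in $U$ has
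\[
m(\Upsilon)\geq n(1-\eta)\,m(U)-m(U\cap X).
\]
So \eqref{E-sub} gives $c\geq(n-1-n\eta)(1-16\eta)-\eta$. Both conclusions are false when $\eta$ is small enough in terms of $n$ and $\e$.
\end{proof}

\section{Sofic dimension one and the range of the two invariants}

We now construct the groups of Theorem \ref{th1}. The point of using finite symmetry groups is that a letter commuting with a group of order $j$ adds at most $1/j$ to the cost.

Let $P=\bigoplus_{j\geq1}\IZ/2$. Let $P_n$ be the sum of the first $2n$ summands, and put $k_n=|P_n|=4^n$. We begin with a free $P$-orbit of letters $a^p$, $p\in P$. For each \emph{level} $n\geq1$ we define the following finite $P_n$-sets.
\begin{itemize}
\item The set $A_n=\{a^p:p\in P_n\}$.
\item For $1\leq i\leq2k_n$, a copy $D_{n,i}$ of $\{1,\dots,2n\}\times\IZ/2$, where $p$ acts on $\{j\}\times\IZ/2$ through its $j$th coordinate. This action is faithful. It has $2n$ orbits, and its stabilizers have order $k_n/2$.
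\item For each $k_n$-element subset $I$ of $\{1,\dots,2k_n\}$, a free orbit $E_{n,I}=\{z_{n,I}^p:p\in P_n\}$. We write $E_n=\bigsqcup_IE_{n,I}$.
\end{itemize}
The alphabet $S$ is the disjoint union of $a^P$ and the $P$-sets induced from all the $D_{n,i}$ and $E_n$. Thus the translates of any one of the sets $A_n$, $D_{n,i}$, $E_n$ by distinct cosets of $P_n$ are disjoint.

The types of level $n$ are the following positive words:
\begin{enumerate}
\item[(a)] $W_y\,y$ for each $y\in\bigsqcup_iD_{n,i}$, where $W_y$ is a word in $A_n$;
\item[(b)] $W_{i,I}\,z_{n,I}$ for each $I$ and $i\in I$, where $W_{i,I}$ is a word in $D_{n,i}$;
\item[(c)] $W\,a$, where $W$ is a word in $E_n$.
\end{enumerate}
Each of the words $W_y$, $W_{i,I}$, $W$ has length $5\ell_n$ and is cut into five blocks of length $\ell_n$. For a type $r$, we write $A_r$ for the alphabet of this word.

We choose the words independently at random. In (b) and (c) the letters are independent and uniform. In (a) the first letter is uniform, and each later letter is uniform among those outside the $P_{n-1}$-orbit of its predecessor. There are four such orbits in $A_n$, so all three chains are admissible.

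\begin{lemma}\label{L-pieces}
There is a constant $K_n$ such that, with probability tending to one as $\ell_n\to\infty$, no word of length greater than $\lceil K_n\log\ell_n\rceil$ occurs twice among the cyclic relators of level $n$. Relators of different levels have no common subword of length two.
\end{lemma}

\begin{proof}
Two occurrences of a word at level $n$ lie in translates of types by elements of the same $P_n$-coset. So we may assume that one lies in a type and the other in a translate by some $q\in P_n$. After dividing the length by at most four, we may also assume that both avoid the last letters in (a)--(c). Let $j$ be the resulting length.

If the occurrences come from different random words or from different positions, expose the letters in order. Each letter of the later occurrence must take a prescribed value, so the probability is at most $2^{-j}$. If they come from the same position of the same word, then $q\neq1$ fixes $j$ consecutive letters. This is impossible in (a) and (c). In (b) it has probability at most $(1-1/4n)^j$, by faithfulness. There are $O_n(\ell_n^2)$ choices, and a union bound proves the first assertion.

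A common subword of relators of levels $n'<n$ consists of letters in $a^P$. All such letters in the first relator lie in one $P_{n-1}$-orbit. No two consecutive such letters of the second relator do.
\end{proof}

Choose the constants $\e_r$ equal within each level, with sum $1/(20k_n)$ over level $n$. Their total is $1/60$. For $r$ of level $n$ put
\[
p_r=\lceil K_n\log\ell_n\rceil,\qquad H_r=(\log\ell_n)^{3/2},\qquad\eta_r=\frac1{32\,k_n|A_r|}.
\]
When $Q=P_N$ with $N\geq n$, the number $\omega_r$ is bounded independently of $N$ and $\ell_n$. We can therefore choose $\ell_n$ and the words so that:
\begin{itemize}
\item Lemma \ref{L-pieces} holds, and each block of $r$ satisfies Lemma \ref{L-word} with $\eta=\eta_r$;
\item $\ell_n\geq3p_r$ and $2k_nH_r\leq(\log\ell_n)^2$;
\item \eqref{E-H} holds for all $c\leq1$ and $N\geq n$.
\end{itemize}
Since all relators are positive, they share no subword with their inverses. We have thus obtained a symmetric presentation, with $Q=P$, of a group $\Lambda$. Put
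\[
\Gamma_0=\Lambda\rtimes P .
\]
By (a) and (b), this group is generated by $P$ and $a$.

\begin{proposition}\label{P-cost}
Every nontrivial Bernoulli action of $\Gamma_0$ has cost at least $9/8$.
\end{proposition}

\begin{proof}
Suppose not. Apply Lemma \ref{L-rel} to the orbit relation of $P$. After subdividing, and composing with elements of $P$, we obtain partial isomorphisms $\phi_j:x\mapsto xw_j$, where the $w_j$ are words in $S$, that generate the orbit relation together with $P$ and satisfy $\sum_j\mu(\dom\phi_j)<1/8$.

Let $\Lambda_N$ be the group presented by the $P_N$-translates of the letters and types of levels at most $N$. Then $\Gamma_0$ is the direct limit of the groups $\Lambda_N\rtimes P_N$. For each $x$, some chain of maps $\phi_j^{\pm1}$ and elements of $P$ leads from $x$ to $xa$, and its product is $a$ because the action is free. So for large $N$, and all $x$ outside a set $X'$ of arbitrarily small measure, there is such a chain that is defined over $\Lambda_N\rtimes P_N$ and has product $a$ in that group. We may also require that it use only the $\phi_j$ with $j\leq N$.

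Fix such an $N$. From now on we use the finite presentation of $\Lambda_N$, with $Q=P_N$ and $T=A_N$, so that $|T|/|Q|=1$. Start from the core associated with $C=\emptyset$. For each $\phi_j$ in use and each $x\in\dom\phi_j$, attach an arc labelled $w_j$ at $x$. Attach an edge labelled $a$ at each $x\in X'$, and attach all $Q$-translates of these arcs and edges. Moving the elements of $Q$ to the end of each chain shows that this complex is spanning. If $X'$ is small enough, then $\beta<1/8$. Hence $\cY(\emptyset,1/8)$ is nonempty.

For a set $J$ of pairs $(n,i)$ with $n\leq N$, let $C_J$ be the $Q$-saturation of the union of the sets $D_{n,i}$ and $E_{n,I}$ with $(n,i)\in J$ and $i\in I$. Put
\[
w(J)=\sum_{(n,i)\in J}\frac1{2k_n}.
\]
Choose $J$ maximal such that $\cY(C_J,1/8-w(J))$ is nonempty. Since $\beta\geq0$, we can then choose $c$ with $0\leq c\leq1/8-w(J)$ such that
\begin{equation}\label{E-min}
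\cY(C_J,c)\neq\emptyset\qquad\text{and}\qquad\cY\big(C_J,\,c-\tfrac1{2k_N}\big)=\emptyset .
\end{equation}
As $w(J)\leq1/8$, the set $J$ has at most $k_n/4$ elements of level $n$. So at every level there is an $I$ for which $E_{n,I}$ is disjoint from $C_J$. Each block of a type $r$ contains every letter of $A_r$, and it follows that $C_J$ is closed.

\begin{claim}
Every $Y\in\cY(C_J,c)$ is sparse.
\end{claim}

\begin{proof}[Proof of Claim 3]
Suppose that sparseness fails for a block of a type $r$ of level $n$, with sets $Z$ and $D$. The edges of $D$ with labels in $A_r$ have mass $k_n\mb(D)$. Therefore
\[
m(Z^*)\leq2k_n\mb(D)<(\log\ell_n)^2m(Z).
\]
Lemma \ref{L-word} gives a set $U_0\subset Z^*$ satisfying \eqref{E-inv} for $A_r$, with constant $\eta_r$. Lemma \ref{L-Green}(2), applied to $\Lambda$, and Lemma \ref{L-gap} give $m(U_0)\geq1/2$. Put $U=U_0P_n$. Since $A_r$ is $P_n$-invariant,
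\[
\sum_{t\in A_r}m\{v\in U:vt\notin U\}\leq|A_r|\,k_n\eta_r\,m(U_0)\leq m(U).
\]

Let $A'=A_r\setminus C_J$ if this set is nonempty, and $A'=A_r$ otherwise. In the second case the paths starting in $Z$ avoid the core, and so does $U$. In both cases, the edges with labels in $A'$ and both ends in $U$ lie outside the core and have mass at least $(|A'|-1)m(U)$. Let $\Upsilon$ be their $Q$-saturation. Translates by distinct cosets of $P_n$ have disjoint labels, and $\mb(UQ)\leq m(U)/k_n$. Hence
\begin{equation}\label{E-gain}
\mb(\Upsilon)-\mb(UQ\setminus X)\geq\frac{(|A'|-2)\,m(U)}{k_n}\geq\frac{|A'|-2}{2k_n}.
\end{equation}

If $r$ is of the form (a) or (c), then $A'$ contains a free $P_n$-orbit, and \eqref{E-gain} is at least $1/4$. Then \eqref{E-sub} gives $\beta(Y)\geq1/4-1/60>1/8$, which is impossible.

If $r$ is of the form (b), then $A'=D_{n,i}$ for some $i$, and \eqref{E-gain} is at least $1/k_n$. Only faces of level $n$ can use an edge of $\Upsilon$, so $\mb(\cF_\Upsilon)\leq1/(20k_n)$. With $J'=J\cup\{(n,i)\}$, Lemma \ref{L-absorb} produces a member of
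\[
\cY\big(C_{J'},\,c-\tfrac1{2k_n}\big).
\]
This contradicts \eqref{E-min} if $J'=J$, and the maximality of $J$ otherwise.
\end{proof}

The set $T$ is disjoint from $C_J$. So Theorem \ref{T-fold} gives $c\geq1-1/60$, contradicting $c\leq1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Identify $P$ with the base group of the lamplighter group $L=(\IZ/2)\wr\IZ$, and let
\[
\Gamma=L*_P\Gamma_0*_P\cdots*_P\Gamma_0,
\]
with $j$ copies of $\Gamma_0$. This group is generated by $L$ and the $j$ copies of $a$.

Every finite part of the multiplication table of $\Lambda$ is that of a finitely presented $C'(1/6)$ group. Such groups are residually finite \cite{Wi,Ag}, so $\Lambda$ is sofic. Soficity is preserved by extensions with amenable quotient \cite{ES1} and by amalgamation over amenable subgroups \cite{ES2,Pa}. Hence $\Gamma$ is sofic, and so is the orbit relation $R$ of a Bernoulli action of $\Gamma$ \cite{EL,Pa}. By \eqref{E-one}, $\slower(R)\geq1$.

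The action restricts to a Bernoulli action of each copy of $\Gamma_0$. Its cost there is at most $2$, and at least $9/8$ by Proposition \ref{P-cost}. As $L$ is amenable, \eqref{E-amalg} gives $\cost(R)\geq1+j/8$, and we may take $j\geq8M$.

It remains to bound $s(R)$. Fix $n$. Let $R_i$ be the orbit relation of the subgroup generated by $L$ and the $j$ copies of $D_{n,i}$. Let $S_I$ be that of the subgroup generated by $L$ and the $j$ copies of $z_{n,I}$. By (b), $S_I\subset R_i$ for each of the $k_n$ indices $i\in I$. By (c), the $S_I$ generate $R$.

A letter $y\in D_{n,i}$ commutes with its stabilizer in $P$, which has order $k_n/2$. So $y$ is generated by $P$ and the restriction of $y$ to a fundamental domain for this stabilizer, a set of measure $2/k_n$. Since $D_{n,i}$ has $2n$ orbits,
\[
\cost(R_i)\leq1+\frac{4nj}{k_n}.
\]
There are $2k_n$ relations $R_i$, and their full groups contain the elements of infinite order of $L$. Theorem \ref{th3} gives $s(R)\leq1+8nj/4^n$. Letting $n\to\infty$, we conclude that $\slower(R)=s(R)=1$.
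\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We first find an ergodic finitely generated relation $R'$ with $\slower(R')=s(R')=1$ and $\cost(R')=c-a+1$. If $c=a$, take the ergodic hyperfinite relation.

Otherwise, start with $R$, $R_i$ and $S_I$ as in the preceding proof. They all contain the orbit relation of $L$, which is ergodic and amenable. Take the product of each of them with the full relation on a finite set, and restrict to a subset of positive measure. By \eqref{E-ind}, this multiplies $\cost(R)-1$ and all the $\cost(R_i)-1$ by a common factor, which can be any positive real number. We choose it so that the new relation $R'$ has cost $c-a+1$.

These operations preserve soficity. The new relations $S_I$ still generate $R'$, because they contain a common ergodic subrelation, along which any chain can be moved into the subset. So Theorem \ref{th3} and \eqref{E-one} again give $\slower(R')=s(R')=1$.

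Now let $R_0\subset R'$ be ergodic and hyperfinite, and let $R''$ be a relation on the same space with a finite treeing of cost $a-1$. After conjugating $R''$, we may assume that it is in free product with $R'$ \cite[Appendix A]{IPP}. Then
\[
R'*R''=R'*_{R_0}(R_0*R'').
\]
The relation $R_0*R''$ is ergodic and treeable of cost $a$, so its upper and lower sofic dimensions equal $a$ \cite[Corollary 7.5]{DKP}. For finitely generated ergodic relations with $\slower=s$, amalgamation over an aperiodic amenable subrelation preserves this equality and adds the values of $s-1$ \cite[Theorem 7.1]{DKP}. Thus $\slower(R'*R'')=s(R'*R'')=a$. By \eqref{E-amalg}, the cost of $R'*R''$ is $(c-a+1)+a-1=c$.
\end{proof}

\begin{thebibliography}{GLVV}

\bibitem[AW]{AW} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

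\bibitem[AO]{AO} G. N. Arzhantseva and A. Yu. Ol'shanskii, \emph{Genericity of the class of groups in which subgroups with a lesser number of generators are free}, Mat. Zametki 59 (1996).

\bibitem[CGFS]{CGFS} F. Chung, R. Graham, P. Frankl and J. Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A 43 (1986).

\bibitem[DS]{DS} M. Donoso-Echenique and E. Silva, \emph{The first $\ell^2$-Betti number, cost and rank gradient of few-relator random groups}, arXiv:2610.29502.

\bibitem[DKP1]{DKP} K. Dykema, D. Kerr and M. Pichot, \emph{Orbit equivalence and sofic approximation}, arXiv:1102.2556.

\bibitem[DKP2]{DKP2} K. Dykema, D. Kerr and M. Pichot, \emph{Sofic dimension for discrete measured groupoids}, arXiv:1111.2842.

\bibitem[EL]{EL} G. Elek and G. Lippner, \emph{Sofic equivalence relations}, J. Funct. Anal. 258 (2010).

\bibitem[ES1]{ES1} G. Elek and E. Szab\'o, \emph{On sofic groups}, J. Group Theory 9 (2006).

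\bibitem[ES2]{ES2} G. Elek and E. Szab\'o, \emph{Sofic representations of amenable groups}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem[Ga1]{Ga} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000).

\bibitem[Ga2]{Ga2} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).

\bibitem[GLVV]{GLVV} G. Gottlob, S. T. Lee, G. Valiant and P. Valiant, \emph{Size and treewidth bounds for conjunctive queries}, J. ACM 59 (2012).

\bibitem[GP]{GP} R. Graham and M. Pichot, \emph{A free product formula for the sofic dimension}, arXiv:1308.0663.

\bibitem[IPP]{IPP} A. Ioana, J. Peterson and S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. 200 (2008).

\bibitem[KM]{KM} A. Kechris and B. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

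\bibitem[KST]{KST} A. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999).

\bibitem[Ke]{Ke} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem[LS]{LS} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[MW]{MW} J. McCammond and D. Wise, \emph{Coherence, local quasiconvexity, and the perimeter of 2-complexes}, Geom. Funct. Anal. 15 (2005).

\bibitem[OAI]{OAI} OpenAI, \emph{A group without fixed price}, preprint, October 2026, github.com/openai/math.

\bibitem[Pa]{Pa} L. P\u aunescu, \emph{On sofic actions and equivalence relations}, J. Funct. Anal. 261 (2011).

\bibitem[PW]{PW} A. Poulin and K. Wr\'obel, \emph{Cost of one-relator groups}, arXiv:2606.23506.

\bibitem[St]{St} J. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).

\bibitem[Wi]{Wi} D. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).

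\end{thebibliography}

\end{document}
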